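# Association schemes of small valency come from groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal X$ be an association scheme with all valencies at most $k$. We prove that $\mathcal X$ is the orbital scheme of a permutation group and is determined by its intersection numbers, unless it has a block with at least two and at most $\exp(C\log^5k)$ points. So for each $k$ only finitely many primitive schemes are non-schurian. We also show that every large scheme whose nontrivial valencies all equal $k$ is the scheme of a Frobenius group, and that every scheme of bounded valency has a schurian quotient with bounded blocks. Finally, we bound the distinguishing number of a primitive coherent configuration from below, independently of the rank. This proves a conjecture on motion stated by Kivva.

## 1. Introduction

A *scheme* is a finite homogeneous coherent configuration, not necessarily commutative. We call its basis relations *colours*. Throughout, $n$ is the number of points, $k\ge2$ is an upper bound on the valencies, and logarithms are natural.

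A scheme is *schurian* if its colours are the orbitals of a permutation group. It is *separable* if every algebraic isomorphism from it to another scheme is induced by a bijection of points. A *parabolic* is an equivalence relation $e$ that is a union of colours; its classes have a common size $n_e$. The scheme is *primitive* if $n_e\in\{1,n\}$ for every parabolic. It is *$k$-equivalenced* if every nondiagonal colour has valency $k$.

A basic problem is to decide when the axioms of a scheme force a group to exist. Ponomarenko and Ryabov [16] ask in particular for a purely combinatorial description of Frobenius groups.

### Previous results

For a pair $(\alpha,\beta)$ of colour $s$, let $p(s)=p(\alpha,\beta)$ be the proportion of points joined to $\alpha$ and to $\beta$ by the same colour. The *indistinguishing number* $c$ is the maximum of $np(s)$ over nondiagonal colours. A $k$-equivalenced scheme is *pseudocyclic* if $c=k-1$.

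Muzychuk and Ponomarenko [13] proved that a pseudocyclic scheme with $n$ large in terms of $k$ is separable and is the scheme of a Frobenius group. Chen and Ponomarenko [7] lowered the threshold to $n>1+6k(k-1)^2$. Ponomarenko [15] proved that any scheme with $n>3ck(k-1)$ is separable. Further criteria for two-valenced and pseudofrobenius schemes appear in [10, 16]. These theorems need information on intersection numbers beyond the valencies.

From the valencies alone, much less was known. Schemes with $k=2$ are treated in [14]. A $k$-equivalenced scheme is the scheme of a Frobenius group for $k=2,3,4$; see [12] and its references.

### New results

Put $N(k)=\exp\big(10^{19}(\log k)^5\big)$. We have not optimised the constant.

**Theorem A.** *Every scheme $\mathcal X$ with valencies at most $k$ satisfies at least one of the following.*

1. *$\mathcal X$ is schurian and separable, and some pair of points has trivial pointwise stabiliser in $\operatorname{Aut}\mathcal X$.*
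2. *$\mathcal X$ has a parabolic $e$ with $1<n_e\le N(k)$.*

*In particular, every primitive scheme with $n>N(k)$ satisfies (1).*

Thus a primitive scheme that is non-schurian or non-separable has a valency at least $\exp(c_0(\log n)^{1/5})$, where $c_0>0$ is absolute. Alternative (2) is needed: take the tensor product of a fixed non-schurian scheme with the regular scheme of a large group.

**Theorem B.** *A $k$-equivalenced scheme is separable and is the scheme of a Frobenius group if either*

- *(a) $n>N(k)$, or*
- *(b) it has parabolics $e_1\subset e_2$ with $1<n_{e_1}<n_{e_2}<n$.*

By (a), equality of valencies alone characterises Frobenius schemes once $n>N(k)$. Part (b) shows that there is no proper pseudofrobenius scheme with $d=3$, in the notation of [16]. This settles the cases $(|\pi|,d)=(1,3)$ and $(2,3)$ left open there.

The next theorem is a combinatorial counterpart of the Schlichting–Bergman–Lenstra theorem [17, 3] on groups with bounded subdegrees.

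**Theorem C.** *There is a function $F$ such that every scheme $\mathcal X$ with valencies at most $k$ has a parabolic $e$ with $n_e\le F(k)$ and $\mathcal X/e$ schurian. Moreover, for every algebraic isomorphism $\mathcal X\to\mathcal X'$, the resulting algebraic isomorphism of quotients is induced by a bijection of points.*

Its proof uses the following inequality, which is useful for all valencies.

**Theorem D.** *Let $e$ be the parabolic generated by a set of colours $s$ with $p(s)\ge p$. Then*
$$p\log n_e\le \frac1n\sum_t n_t\log n_t,$$
*where $t$ runs over all colours and $n_t$ is the valency of $t$. Consequently, in a primitive scheme with $n>1$,*
$$n-c\ \ge\ \frac{1}{\log n}\sum_t n_t\log\frac n{n_t}\ \ge\ \frac{n\log(n/k)}{\log n}.$$

The number $n-c$ is Babai's minimal distinguishing number. He bounded it below by $(n-k)/(\text{rank}-1)$ in [1]. Sun and Wilmes [18] obtained estimates for unbounded rank in proving their bound $\exp(\widetilde O(n^{1/3}))$ on automorphism groups. For Hamming schemes $H(d,q)$ with $d$ fixed and $q\to\infty$, our first lower bound is sharp up to a factor $2+o(1)$.

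The motion bound below was conjectured, up to the constant, in the concluding section of Kivva's paper [11].

**Corollary E.** *Let $\mathcal X$ be primitive with all valencies at most $(1-\varepsilon)n$. Then every nonidentity automorphism moves at least $\varepsilon n/\log n$ points. Moreover, there is a set of at most $\lceil2\varepsilon^{-1}\log^2n\rceil$ points whose colours distinguish all points. Hence $|\operatorname{Aut}\mathcal X|\le\exp(O(\varepsilon^{-1}\log^3n))$.*

None of these results uses the classification of finite simple groups. We do not know whether $N(k)$ can be replaced by a polynomial. Non-Desarguesian affine planes show that Theorem B(a) can fail at $n=(k+1)^2$. We do not settle the case $(|\pi|,d)=(2,2)$ of [16].

### Method

If random quadrilaterals are determined by their sides and two related conditions hold, we build an approximate isomorphism and correct it to an exact one. This combines the Desargues-type arguments of [13, 15] with self-correction in the spirit of [4].

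Otherwise we construct a random walk whose entropy growth is paid for by a potential bounded by $\log k$. The walk is then confined to a small parabolic class. Proving entropy inequalities along a heat flow is a standard idea in analysis; see, for example, [6].

## 2. Preliminaries

We use [8] for basic facts. Let $\Omega$ be the point set and $r(\alpha,\beta)$ the colour of a pair. The diagonal colour is $1$ and the transpose of $s$ is $s^*$. For a relation $s$, put $\alpha s=\{\beta:(\alpha,\beta)\in s\}$. For colours $s,t$, let $st$ be the set of colours in their composition. Random points are uniform and independent unless stated otherwise.

We identify the colours of algebraically isomorphic schemes $\mathcal X,\mathcal X'$. If $r(\kappa,\lambda)=r(\kappa',\lambda')$, equality of intersection numbers gives a bijection $f:\Omega\to\Omega'$ with
$$r(\kappa',fx)=r(\kappa,x),\qquad r(\lambda',fx)=r(\lambda,x)\qquad(x\in\Omega).\tag{2.1}$$
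An algebraic isomorphism preserves parabolics and induces algebraic isomorphisms of quotients. The valencies of $\mathcal X/e$ are at most $kn_e$.

Let $\mathcal A$ be the algebra of real matrices whose $(\alpha,\beta)$ entry depends only on $r(\alpha,\beta)$. For $X\in\mathcal A$, the number $\tau(X)=\operatorname{tr}X/n$ is the common diagonal entry. All rows and columns of $X$ have the same number of nonzero entries, called its *width*. Stochastic matrices in $\mathcal A$ are doubly stochastic. Let $P_s$ be the adjacency matrix of $s$ divided by $n_s$.

The *$\gamma$-cells* are the sets $\gamma t$, and $[\alpha]_\gamma$ is the $\gamma$-cell containing $\alpha$. Thus $p(\alpha,\beta)=\Pr_\gamma(\beta\in[\alpha]_\gamma)$, and
$$s\in r(\alpha,\gamma)\,r(\gamma,\beta)\iff \alpha s\cap[\beta]_\gamma\ne\varnothing.\tag{2.2}$$

The edges of one colour from one $\gamma$-cell to another form a biregular graph. So the space of functions constant on $\gamma$-cells is $\mathcal A$-invariant. The orthogonal projection $\Pi_\gamma$ onto this space averages over cells. Since $\mathcal A$ is closed under transposition, **$\Pi_\gamma$ commutes with $\mathcal A$**.

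Probability distributions are row vectors. Write $H$ for entropy, $\mathrm{KL}$ for relative entropy, and $\operatorname{ov}(\mu,\nu)=\sum_x\min(\mu(x),\nu(x))$ for overlap. Our potential is
$$D(\mu)=\mathbb E_\gamma\big[H(\mu\Pi_\gamma)-H(\mu)\big]=\mathbb E_\gamma\,\mathrm{KL}(\mu\,\|\,\mu\Pi_\gamma).$$
Cells have at most $k$ points, so $0\le D(\mu)\le\log k$. For a point mass, $D=\frac1n\sum_tn_t\log n_t$.

## 3. Proof of Theorem D and Corollary E

Let $R$ be the union of the given nondiagonal colours and their transposes, and let $L$ be the Laplacian of the graph $R$. Its components are the $e$-classes. Start from a point mass $\mu_0$ and put $\mu_x=\mu_0\exp(-xL)$. For $x>0$, the distribution $\mu_x$ is positive exactly on one $e$-class. It tends to the uniform distribution on that class.

Put $\psi(a,b)=(a-b)(\log a-\log b)$ for $a,b>0$, and $\psi(0,0)=0$. This function is convex. Let
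$$J(\mu)=\tfrac12\sum_{(\alpha,\beta)\in R}\psi(\mu(\alpha),\mu(\beta)).$$
Differentiation gives $\frac d{dx}H(\mu_x)=J(\mu_x)$. Since $\Pi_\gamma$ commutes with $L$, we also have $\frac d{dx}H(\mu_x\Pi_\gamma)=J(\mu_x\Pi_\gamma)$.

Edges inside a $\gamma$-cell contribute zero to $J(\mu_x\Pi_\gamma)$. By biregularity and Jensen's inequality, the edges between two distinct cells contribute no more to $J(\mu_x\Pi_\gamma)$ than to $J(\mu_x)$. Each edge of $R$ lies inside a cell with probability at least $p$. Therefore
$$\mathbb E_\gamma J(\mu_x\Pi_\gamma)\le(1-p)J(\mu_x),\qquad\text{so}\qquad \frac d{dx}D(\mu_x)\le-p\,\frac d{dx}H(\mu_x).$$
Integrating and using $D\ge0$ gives $p\log n_e\le D(\mu_0)$, which is the first assertion.

In a primitive scheme, apply this to a nondiagonal colour with $p(s)=c/n$. It generates a parabolic with $n_e=n$, and the second assertion follows. ∎

For Corollary E, we get $n-c\ge\varepsilon n/\log n$. If an automorphism $g$ moves $\alpha$, each fixed point has the same colour to $\alpha$ and to $g\alpha$. So $g$ fixes at most $c$ points.

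As in [1], the probability that $m$ random points fail to distinguish some pair is at most $\binom n2\exp(-m\varepsilon/\log n)$. This is less than $1$ when $m\ge2\varepsilon^{-1}\log^2n$. A distinguishing set of size $m$ gives $|\operatorname{Aut}\mathcal X|\le n^m$. ∎

## 4. Reconstruction and the proof of Theorem C

A quadrilateral $(x_0,x_1,x_2,x_3)\in\Omega^4$ is *determined modulo $e$* if all colours in
$$r(x_0,x_1)r(x_1,x_2)\ \cap\ r(x_0,x_3)r(x_3,x_2)$$
have the same image in $\mathcal X/e$. This depends only on the four side colours. In that case, every quadrilateral with the same side colours in an algebraically isomorphic scheme has the same colour on the diagonal $x_0x_2$, modulo $e$.

Given two opposite vertices of a random quadrilateral, the law of its side colours depends only on the colour joining those vertices. Hence fixing one vertex does not change this law.

For $(\omega,\alpha)\in s$, let $\pi_s$ be the law of $(r(\gamma,\omega),r(\gamma,\alpha))$ for random $\gamma$. It depends only on $s$ and the intersection numbers. Note that $\operatorname{ov}(\pi_s,\pi_1)=p(s)$.

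Call a parabolic $e$ *resolving* if the following hold.

- **(R1)** A random quadrilateral is determined modulo $e$ with probability at least $14/15$.
- **(R2)** If $s,s'$ have different images in $\mathcal X/e$, then $\operatorname{ov}(\pi_s,\pi_{s'})<1/15$.
- **(R3)** For all $\omega,\alpha$, more than half of the points $\gamma$ satisfy $[\alpha]_\omega\cap[\alpha]_\gamma\subseteq\alpha e$.

**Proposition 4.1.** *Let $\mathcal X_{i+1}=\mathcal X_i/e_i$ for $0\le i\le3$, with each $e_i$ resolving. Then $\mathcal X_4$ is schurian. For every algebraic isomorphism $\mathcal X_0\to\mathcal X_0'$, the resulting algebraic isomorphism $\mathcal X_4\to\mathcal X_4'$ is induced by a bijection of points.*

*In particular, if the diagonal is resolving in $\mathcal X$, then $\mathcal X$ is schurian and separable.*

*Proof.* Let $\Omega,\Omega'$ be the point sets of $\mathcal X_0,\mathcal X_0'$. Write $r_i$ for the colour of the image of a pair in $\mathcal X_i$ or $\mathcal X_i'$.

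*Step 1: an approximate isomorphism.* Call a colour $t$ of $\mathcal X_0$ *good* if, for $(\kappa,\lambda)\in t$, the quadrilateral $(x,\kappa,y,\lambda)$ is determined modulo $e_0$ for at least $13/15$ of the pairs $(x,y)$. By (R1) and Markov's inequality, the valencies of the good colours sum to at least $|\Omega|/2$.

Take pairs $(\kappa,\lambda)$ and $(\kappa',\lambda')$ of the same good colour, and a bijection $f$ as in (2.1). Then $r_1(fx,fy)=r_1(x,y)$ for at least $13/15$ of all pairs.

*Step 2: correction at every point.* We claim that for each $\alpha\in\Omega$ there is $g\alpha\in\Omega'$ with
$$\Pr_z\big[r_2(g\alpha,fz)=r_2(\alpha,z)\big]\ge8/15.\tag{4.1}$$
We may take $g\kappa=\kappa'$ and $g\lambda=\lambda'$. For any other $\alpha$, choose $x,y,z$ at random. With probability at least $1-3\cdot\frac2{15}-\frac1{15}=\frac8{15}$, both of the following hold:

- $f$ preserves $r_1$ on the pairs $xy$, $xz$ and $yz$;
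- the image of $(\alpha,x,z,y)$ in $\mathcal X_1$ is determined modulo $e_1$.

Fix $x,y$ for which the conditional probability is at least $8/15$. Since $r_1(fx,fy)=r_1(x,y)$, we can choose $g\alpha$ with $r_1(g\alpha,fx)=r_1(\alpha,x)$ and $r_1(g\alpha,fy)=r_1(\alpha,y)$. For each successful $z$, the quadrilaterals $(\alpha,x,z,y)$ and $(g\alpha,fx,fz,fy)$ have the same $r_1$-colours on their sides. This proves (4.1).

*Step 3: exactness.* Let $\alpha,\beta$ be arbitrary, and put $s=r_2(\alpha,\beta)$ and $s'=r_2(g\alpha,g\beta)$. The events in (4.1) for $\alpha$ and $\beta$ hold together with probability at least $1/15$. Both $z$ and $fz$ are uniform, so $\operatorname{ov}(\pi_s,\pi_{s'})\ge1/15$ in $\mathcal X_2$. By (R2),
$$r_3(g\alpha,g\beta)=r_3(\alpha,\beta).$$
This includes the diagonal colour, so $g$ induces a well-defined injection of the points of $\mathcal X_3$ into those of $\mathcal X_3'$. It is therefore a colour-preserving bijection, and it descends to $\mathcal X_4$.

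*Step 4: schurity.* Take $\mathcal X_0'=\mathcal X_0$ and the identity algebraic isomorphism. Two pairs of the same colour in $\mathcal X_4$ have representatives $(\omega,\alpha)$ and $(\omega',\alpha')$ of the same colour in $\mathcal X_0$.

Choose $\gamma'$ such that $r_0(\omega',\gamma')$ is good and the inclusion in (R3) holds in $\mathcal X_3$ for the images of $\omega',\alpha',\gamma'$. The first condition holds for at least half of the points, and the second for more than half. Choose $\gamma$ so that $(\omega,\alpha,\gamma)$ and $(\omega',\alpha',\gamma')$ have the same colours.

Steps 1–3 give an automorphism of $\mathcal X_3$ taking the image of $(\omega,\gamma)$ to that of $(\omega',\gamma')$. It sends $\alpha$ into $[\alpha']_{\omega'}\cap[\alpha']_{\gamma'}$, computed in $\mathcal X_3$. So on $\mathcal X_4$ it takes the first given pair to the second. ∎

**Lemma 4.2.** *The parabolic $e$ generated by all colours with $p(s)\ge1/(15k^2)$ is resolving, and $n_e\le k^{15k^2}$.*

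*Proof.* The size bound is Theorem D. If $U$ is disjoint from $\alpha e$ and $|U|\le k^2$, the union bound gives
$$\Pr_\gamma\big([\alpha]_\gamma\cap U\ne\varnothing\big)<1/15.\tag{4.2}$$

For (R1), fix $x_0,x_1,x_2$. Let $U$ be the union of the sets $x_0s$ over those $s\in r(x_0,x_1)r(x_1,x_2)$ whose image differs from that of $r(x_0,x_2)$. Then $|U|\le k^2$ and $U\cap x_2e=\varnothing$. Apply (2.2) and (4.2) with $\alpha=x_2$ and $\gamma=x_3$.

For (R2), take $(\omega,\alpha)\in s$ and $U=\omega s'$. The overlap is at most $\pi_s(\operatorname{supp}\pi_{s'})$, which by (2.2) is the probability in (4.2).

For (R3), take $U=[\alpha]_\omega\setminus\alpha e$. ∎

*Proof of Theorem C.* Apply Lemma 4.2 four times in succession, and then Proposition 4.1. With $k_0=k$ and $k_{i+1}=k_i^{15k_i^2+1}$, the valencies of $\mathcal X_i$ are at most $k_i$. We may take $F(k)=k_4$. ∎

This already shows that primitive schemes with $n>k^{15k^2}$ are schurian and separable. The next two sections give the quasipolynomial bound.

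## 5. Small ambiguity gives a group

Let $W\in\mathcal A$ be stochastic. For a set $C$, put $W(\omega,C)=\sum_{\alpha\in C}W(\omega,\alpha)$. When this is positive, let $\rho_{\omega,C}$ be the row $W(\omega,\cdot)$ conditioned on $C$.

The *$W$-experiment* is as follows. Choose $\omega,\gamma$ at random. Choose $\alpha$ from $W(\omega,\cdot)$, put $C=[\alpha]_\gamma$, and choose $\beta$ from $\rho_{\omega,C}$. The pair $(\gamma,\alpha)$ is uniform. Given $\omega,\gamma,C$, the points $\alpha,\beta$ are independent with law $\rho_{\omega,C}$. Define the *ambiguity* of $W$ by
$$\eta(W)=\Pr(\alpha\ne\beta).$$

**Proposition 5.1.** *If $\eta(W)\le1/60$ for every stochastic $W\in\mathcal A$ of width at most $k^2$, then alternative (1) of Theorem A holds.*

*Proof.* We check that the diagonal is resolving.

(R1). Choose $x_0,\dots,x_3$ at random. Then choose uniformly a walk $x_0,y_1,y_2,x_3$ with the same three colours as $x_0,x_1,x_2,x_3$. Conditional on $s=r(x_0,x_1)$ and $t=r(x_1,x_2)$, the tuple $(x_0,x_3,x_2,y_2)$ has the law of $(\omega,\gamma,\alpha,\beta)$ in the $P_sP_t$-experiment. So $\Pr(y_2\ne x_2)\le1/60$. By reversal, $\Pr(y_1\ne x_1)\le1/60$.

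When the walk is not unique, the new walk differs from the old one with probability at least $1/2$. Hence the walk is unique with probability at least $14/15$. By (2.2), uniqueness implies that the quadrilateral is determined.

(R2). Let $s\ne s'$ and $W=(P_s+P_{s'})/2$, which has width at most $2k\le k^2$. Condition on $\omega$, $\gamma$ and $C=\gamma u$, and put $t=r(\gamma,\omega)$. The two possible colours of $(\omega,\alpha)$ then have probabilities proportional to $\pi_s(t,u)$ and $\pi_{s'}(t,u)$. Therefore
$$\eta(W)\ge\sum_{t,u}\frac{\pi_s(t,u)\pi_{s'}(t,u)}{\pi_s(t,u)+\pi_{s'}(t,u)}\ge\tfrac12\operatorname{ov}(\pi_s,\pi_{s'}),$$
where terms with zero denominator are omitted. So the overlap is at most $1/30$.

(R3). The size of $[\alpha]_\omega\cap[\alpha]_\gamma$ depends only on the colours of the triangle $(\omega,\alpha,\gamma)$. For $(\omega,\alpha)\in s$, it therefore exceeds $1$ with probability at most $2\eta(P_s)\le1/30$ over $\gamma$.

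By Proposition 4.1, $\mathcal X$ is schurian and separable.

Averaging the last estimate gives a pair $\omega,\gamma$ such that at least $29/30$ of the points are determined by their colours to $\omega$ and $\gamma$. The pointwise stabiliser of this pair fixes all those points. But $p(s)=\operatorname{ov}(\pi_s,\pi_1)\le1/30$ for $s\ne1$, so a nonidentity automorphism fixes at most $n/30$ points. The stabiliser is therefore trivial. ∎

## 6. Large ambiguity gives a small parabolic

**Proposition 6.1.** *Suppose $\eta(W)>1/60$ for some stochastic $W\in\mathcal A$ of width at most $k^2$. Then there is a parabolic $e$ with $n_e\le N(k)/240$ such that, for every $\alpha$,*
$$\Pr_\gamma\big(|[\alpha]_\gamma\cap\alpha e|\ge2\big)\ge1/240.$$

Theorem A follows at once from Propositions 5.1 and 6.1.

### Entropy estimates

For a symmetric nonnegative matrix $X$, put
$$\mathcal E_X(f)=\tfrac12\sum_{\alpha,\beta}X(\alpha,\beta)(f(\alpha)-f(\beta))^2.$$
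For a distribution $\rho$, write $\rho(g)$ for the mean of $g$, and put $\operatorname{Ent}_\rho(g)=\rho(g\log g)-\rho(g)\log\rho(g)$. If $f\ge0$ and $\rho_*$ is the least positive value of $\rho$, then
$$\operatorname{Var}_\rho(f)\le\operatorname{Ent}_\rho(f^2)\le\big(2+\log(1/\rho_*)\big)\operatorname{Var}_\rho(f).\tag{6.1}$$

Both bounds are standard. For the first, normalise $\rho(f^2)=1$. Jensen's inequality gives $\operatorname{Ent}_\rho(f^2)\ge-2\log\rho(f)\ge1-\rho(f)^2$. For the second, put $g=f-\rho(f)$. Rothaus's inequality [2, Lemma 5.1.4] states that $\operatorname{Ent}_\rho(f^2)\le\operatorname{Ent}_\rho(g^2)+2\rho(g^2)$. It remains to use $g^2\le\rho(g^2)/\rho_*$ on the support of $\rho$.

For stochastic $W\in\mathcal A$, define
$$V_W(f)=\mathbb E_\gamma\sum_{\omega,C}W(\omega,C)\operatorname{Var}_{\rho_{\omega,C}}(f)=\frac n2\,\mathbb E\,(f(\alpha)-f(\beta))^2.$$
Here $C$ runs over the $\gamma$-cells, and the last expectation is in the $W$-experiment.

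**Lemma 6.2.** *For every distribution $\mu$, we have $D(\mu)-D(\mu W^{\mathsf T})\ge V_W(\sqrt\mu)$.*

*Proof.* Fix $\gamma$. Consider the two laws $\mu(\alpha)W(\omega,\alpha)$ and $(\mu\Pi_\gamma)(\alpha)W(\omega,\alpha)$ on pairs $(\alpha,\omega)$. Their relative entropy is $\mathrm{KL}(\mu\|\mu\Pi_\gamma)$. By commutation, their $\omega$-marginals are $\mu W^{\mathsf T}$ and $\mu W^{\mathsf T}\Pi_\gamma$.

Given $\omega$ and $C=[\alpha]_\gamma$, the first conditional law of $\alpha$ is proportional to $\mu(\alpha)\rho_{\omega,C}(\alpha)$, and the second is $\rho_{\omega,C}$. Apply the chain rule, revealing $\omega$, then $C$, then $\alpha$. Dropping the nonnegative middle term gives
$$\mathrm{KL}(\mu\|\mu\Pi_\gamma)\ge\mathrm{KL}(\mu W^{\mathsf T}\|\mu W^{\mathsf T}\Pi_\gamma)+\sum_{\omega,C}W(\omega,C)\operatorname{Ent}_{\rho_{\omega,C}}(\mu).$$
Now use (6.1) and average over $\gamma$. ∎

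### Proof of Proposition 6.1

Put
$$b=\frac1{120},\qquad\delta=\frac b8,\qquad T=\frac{(\log k)^2}{b\delta^2}.$$

**Step 1: an almost invariant function with small support.** Let $D_j$ be the mean of $D$ over the rows of $(W^{\mathsf T})^j$. Since $0\le D_j\le\log k$, there is $j$ with
$$0\le j\le\frac{\log k}{b\delta},\qquad D_j-D_{j+1}\le b\delta.$$
Let $f_x$, for $x\in\Omega$, be the entrywise square roots of the rows of $(W^{\mathsf T})^j$. Each is a unit vector supported on at most $k^{2j}\le\exp(2T\delta)$ points. Put
$$a(\alpha,\beta)=\tfrac12\sum_x(f_x(\alpha)-f_x(\beta))^2.$$
This is symmetric and depends only on $r(\alpha,\beta)$. Averaging Lemma 6.2 over the rows gives $\mathbb E\,a(\alpha,\beta)\le b\delta$ in the $W$-experiment.

Let $B$ be the set of pairs of distinct points with $a\le\delta$. It is a symmetric union of colours. Since $\eta(W)>2b$, Markov's inequality gives $\Pr((\alpha,\beta)\in B)\ge b$.

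The graph $B$ induces a regular graph on each $\gamma$-cell. Let $w_\gamma(\alpha,\beta)$ be the reciprocal of its degree if $(\alpha,\beta)\in B$ lies within a cell, and zero otherwise. The matrix $w_\gamma$ is symmetric, with row sums $0$ or $1$. Its entries depend only on the colours of $(\gamma,\alpha,\beta)$, so $w=\mathbb E_\gamma w_\gamma$ lies in $\mathcal A$. The row sum of $w$ is the probability that $\alpha$ has a $B$-neighbour in $[\alpha]_\gamma$, and so lies in $[b,1]$.

For a symmetric union of colours $R\subseteq B$, let $w_R$ agree with $w$ on $R$ and vanish elsewhere. Let $\sigma(R)$ be its row sum, and put $L_R=\sigma(R)I-w_R$. Then $\langle f,L_Rf\rangle=\mathcal E_{w_R}(f)\ge0$. We have
$$\frac1n\sum_x\mathcal E_w(f_x)=\frac1n\sum_{\alpha,\beta}w(\alpha,\beta)a(\alpha,\beta)\le\delta,$$
so some $f=f_x$ satisfies $\langle f,L_Bf\rangle\le\delta$.

No entry of a positive semidefinite matrix in $\mathcal A$ exceeds its diagonal entry. By Jensen's inequality and Cauchy–Schwarz,
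$$\exp(-2T\delta)\le\langle f,\exp(-2TL_B)f\rangle\le\|f\|_1^2\,\tau(\exp(-2TL_B))\le\exp(2T\delta)\,\tau(\exp(-2TL_B)).\tag{6.2}$$

**Step 2: discarding colours.** Choose a symmetric union of colours $R\subseteq B$, possibly empty, maximising
$$\Psi(R)=\frac1{2T}\log\tau(\exp(-2TL_R))+\frac{\sigma(R)}2.$$
By (6.2), $\Psi(B)\ge-2\delta+b/2=b/4$. The first term of $\Psi$ is never positive, so
$$\sigma(R)\ge b/2=1/240.\tag{6.3}$$

Put $v=w_R$, $L=L_R$, $K=\exp(-TL)$, $M=\exp(-2TL)$ and $z=\tau(M)$. The matrices $K,M\in\mathcal A$ are symmetric and stochastic. The eigenvalues of $K$ lie in $(0,1]$, and $\tau(L)\le1$. Hence
$$\tau(K)\ge z\ge\exp(-2T).$$

Suppose $v(\alpha,\beta)>0$. Let $s=r(\alpha,\beta)$ and $U=s\cup s^*$, so that $\sigma(U)>0$. The function $X\mapsto\log\operatorname{tr}\exp X$ is convex on symmetric matrices; this is the Peierls–Bogoliubov inequality [5]. Its tangent inequality at $-2TL$ gives
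$$0\ge\Psi(R\setminus U)-\Psi(R)\ge\frac{\tau(L_UM)}z-\frac{\sigma(U)}2=\sigma(U)\Big(\frac12-\frac{M(\alpha,\beta)}z\Big).$$
Thus
$$M(\alpha,\beta)\ge z/2\quad\text{whenever }v(\alpha,\beta)>0.\tag{6.4}$$

**Step 3: a new random walk.** Define $Q(\alpha,\omega)=K(\alpha,\omega)^2/z$. This is a symmetric stochastic matrix in $\mathcal A$. If $v(\alpha,\beta)>0$, then (6.4) gives
$$\sum_\omega\sqrt{Q(\alpha,\omega)Q(\beta,\omega)}\ge1/2.$$
For any two distributions, Cauchy–Schwarz gives $(\sum\sqrt{\mu\nu})^2\le2\operatorname{ov}(\mu,\nu)$. So rows $\alpha$ and $\beta$ of $Q$ have overlap at least $1/8$.

We claim that $\mathcal E_Q(f)\le T\mathcal E_v(f)$ for every real $f$. Let $\Phi$ be the diagonal matrix with diagonal $f$, and put
$$g(x)=\operatorname{tr}\big(\Phi\exp(-xL)\,\Phi\exp(-(2T-x)L)\big).$$
In an orthonormal eigenbasis of $L$, this is a nonnegative combination of exponentials in $x$. So $g$ is convex. Direct calculation gives $g(0)-g(T)=z\,\mathcal E_Q(f)$ and
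$$-g'(0)=\tfrac12\sum_{\alpha,\beta}v(\alpha,\beta)M(\alpha,\beta)(f(\alpha)-f(\beta))^2\le z\,\mathcal E_v(f).$$
The claim follows from $g(0)-g(T)\le-Tg'(0)$.

Now replace $Q(\alpha,\omega)$ by zero wherever $K(\alpha,\omega)<z/32$. Each deleted entry is at most $K(\alpha,\omega)/32$. So every row loses the same mass, at most $1/32$. Rescale to obtain a symmetric stochastic matrix $Y\in\mathcal A$. It has the following properties.

- **(Y1)** Its diagonal is positive, and each nonzero entry is at least $z/1024\ge\exp(-2T-7)$.
- **(Y2)** If $v(\alpha,\beta)>0$, its rows $\alpha$ and $\beta$ have overlap at least $1/16$.
- **(Y3)** $\mathcal E_Y\le2\mathcal E_Q\le2T\mathcal E_v$.

**Step 4: the potential pays for entropy growth.** Let $\mu$ be any distribution and $f=\sqrt\mu$. By (6.1), (Y1) and (Y3),
$$\begin{aligned}H(\mu Y)-H(\mu)&=\sum_\omega\operatorname{Ent}_{Y(\omega,\cdot)}(\mu)\\&\le(2T+9)\sum_{\omega,\alpha}Y(\omega,\alpha)(f(\alpha)-f(\omega))^2\\&\le4T(2T+9)\,\mathcal E_v(f).\end{aligned}\tag{6.5}$$

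Let $v_\gamma$ be the restriction of $w_\gamma$ to $R$. It is symmetric, has row sums at most $1$, and is supported within $\gamma$-cells. Also $\mathbb E_\gamma v_\gamma=v$.

Fix $\gamma$ and $\omega$. Let $m(\alpha)$ be the mean of $f$ on $[\alpha]_\gamma$ with weights $Y(\omega,\cdot)$, taken to be zero if all these weights vanish. Since $m$ is constant on cells,
$$\begin{aligned}\sum_\alpha Y(\omega,\alpha)(f(\alpha)-m(\alpha))^2&\ge\sum_{\alpha,\beta}v_\gamma(\alpha,\beta)\,Y(\omega,\alpha)(f(\alpha)-m(\alpha))^2\\&\ge\tfrac14\sum_{\alpha,\beta}v_\gamma(\alpha,\beta)\min\{Y(\omega,\alpha),Y(\omega,\beta)\}(f(\alpha)-f(\beta))^2.\end{aligned}$$
The last step symmetrises in $\alpha,\beta$ and uses $x^2+y^2\ge(x-y)^2/2$.

Sum over $\omega$, use (Y2), and average over $\gamma$. With Lemma 6.2 this gives
$$D(\mu)-D(\mu Y)\ge V_Y(f)\ge\mathcal E_v(f)/32.$$
Combining this with (6.5), we obtain for every $\mu$
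$$H(\mu Y)-H(\mu)\le128\,T(2T+9)\big(D(\mu)-D(\mu Y)\big).\tag{6.6}$$

Let $e$ be the parabolic generated by the support of $Y$, and let $\mu_0$ be a point mass. Since $Y$ is symmetric with positive diagonal, $\mu_0Y^i$ tends to the uniform distribution on an $e$-class. Summing (6.6) along this sequence gives
$$\log n_e\le128\,T(2T+9)\log k\le4\cdot10^{18}(\log k)^5,$$
because $T=64\cdot120^3(\log k)^2$. Hence $n_e\le N(k)/240$.

Finally, (Y2) shows that $e$ contains the support of $v$. Therefore
$$\Pr_\gamma\big(|[\alpha]_\gamma\cap\alpha e|\ge2\big)\ge\mathbb E_\gamma\sum_\beta v_\gamma(\alpha,\beta)=\sigma(R)\ge1/240$$
by (6.3). This proves Proposition 6.1 and Theorem A. ∎

**Remark.** A primitive *commutative* scheme with $n>N(k)$ is the scheme of an affine group, so $n$ is a prime power. Indeed, $G=\operatorname{Aut}\mathcal X$ has order at most $nk$ by Theorem A. Its permutation character is multiplicity-free with at least $n/k$ constituents, so its commuting probability is at least $k^{-2}$.

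Guralnick and Robinson [9] bound this probability above by $|G:\operatorname{Fit}(G)|^{-1/2}$. Since $|G|\ge n>k^4$, the Fitting subgroup is nontrivial, and the primitive group $G$ is affine. This remark depends, through [9], on the classification of finite simple groups.

## 7. Proof of Theorem B

Let $\mathcal X$ be $k$-equivalenced. It suffices to establish alternative (1) of Theorem A. A point stabiliser then has order at most $k$, and all its orbits on the other points have size $k$. These orbits are regular, so the group is Frobenius.

We need three facts about a parabolic $e$. The first two are known [8, 16].

**(E1)** *If $\gamma\notin\alpha e$, then $[\alpha]_\gamma\cap\alpha e=\{\alpha\}$.*

The cell $[\alpha]_\gamma$ has the same number $a$ of points in each class it meets, so $a\mid k$. The union of these classes has $kn_e/a$ points and is a union of $\gamma$-cells of size $k$. So $a\mid n_e$. Since $n_e\equiv1\pmod k$, we get $a=1$.

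**(E2)** *If $x\ne y$ lie in one class and $\gamma$ lies outside it, then $[\gamma]_x\cap[\gamma]_y=\{\gamma\}$.*

By (E1), $y$ is determined by its colours to $x$ and $\gamma$. The three colours of this triangle have equal valencies, so its three intersection numbers are equal. All are therefore $1$.

**(E3)** *Let $\Lambda$ consist of more than $k$ points of one class, and let $\beta$ lie outside that class. For any $\alpha$, the only colour in $\bigcap_{x\in\Lambda}r(\alpha,x)r(x,\beta)$ is $r(\alpha,\beta)$.*

If $s$ lies in the intersection, (2.2) gives a point of $\alpha s\cap[\beta]_x$ for each $x\in\Lambda$. Since $|\alpha s|\le k$, two values of $x$ give the same point. By (E2), that point is $\beta$.

### Part (a)

Suppose the hypothesis of Proposition 5.1 fails, and take $e$ from Proposition 6.1. By (E1), the event $|[\alpha]_\gamma\cap\alpha e|\ge2$ forces $\gamma\in\alpha e$. So $n_e/n\ge1/240$, and $n\le N(k)$. Thus Proposition 5.1 applies whenever $n>N(k)$.

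### Part (b)

Let $\mathcal X'$ be algebraically isomorphic to $\mathcal X$. Take $(\kappa,\lambda)\in e_1$ with $\kappa\ne\lambda$, and any pair $(\kappa',\lambda')$ of the same colour in $\mathcal X'$. We extend this correspondence to a colour-preserving bijection.

Put $\Delta_i=\kappa e_i$ and $\Gamma=\Delta_2\setminus\Delta_1$. Let $f$ be as in (2.1), restricted to $(\Omega\setminus\Delta_1)\cup\{\kappa,\lambda\}$.

Let $\beta\in\Gamma$ and $\alpha\notin\Delta_2$, and put $s=r(f\alpha,f\beta)$. By (2.2), the cell $\alpha s$ contains a point of $[\beta]_\kappa$ and a point of $[\beta]_\lambda$. Both lie in $\Delta_2$, so they coincide by (E1). By (E2) for $e_1$, they equal $\beta$. Hence $s=r(\alpha,\beta)$.

Since $|\Gamma|\ge n_{e_1}>k$, (E3) with $\Lambda=\Gamma$ shows that $f$ preserves colours within $\Omega\setminus\Delta_2$. Taking $\Lambda$ to be another $e_2$-class shows that it preserves colours within $\Gamma$. So $f$ preserves colours on its whole domain.

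Repeat the construction from two distinct points of another $e_1$-class $\Delta^*$ and their images under $f$. By (E2), the two maps agree on their common domain. Their union is defined on $\Omega$ and preserves all colours, except possibly those between $\Delta_1$ and $\Delta^*$. These are preserved too, by (E3) applied to a third $e_1$-class. The union is therefore a colour-preserving bijection, and $\mathcal X$ is separable.

Taking $\mathcal X'=\mathcal X$ shows that $\operatorname{Aut}\mathcal X$ is transitive on each colour in $e_1$. Now let $(\kappa,\beta)$ and $(\kappa',\beta')$ have the same colour outside $e_1$. Choose $\lambda\in\kappa e_1\setminus\{\kappa\}$, and then $\lambda'$ so that the two triangles have the same colours. The automorphism taking $(\kappa,\lambda)$ to $(\kappa',\lambda')$ takes $\beta$ to $\beta'$ by (E2). So $\mathcal X$ is schurian.

Finally, an automorphism fixing $\kappa$ and $\lambda$ fixes $\Omega\setminus\Delta_1$ pointwise by (E2). It then fixes $\Delta_1$ pointwise by (E1). ∎
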